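\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,natbib,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\uu}{\underline{u}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ipr}[2]{\langle #1,#2\rangle}
\newcommand{\cvp}{\overset{p}{\to}}
\newcommand{\cvd}{\overset{d}{\to}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\argmin}{argmin}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Optimal convex $M$-estimation from fixed to proportional dimension}
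\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how accurately the coefficients of a linear model can be estimated by minimising a convex loss, when the error distribution is unknown and the dimension $d$ may be comparable with the sample size $n$. For Gaussian covariates, we show that the smallest error of any convex $M$-estimator is governed by the equation $r^2i^*(p_r)=d/n$. Here $p_r$ is the density of the errors after adding Gaussian noise of variance $r^2$, and $i^*$ is the antitonic information of Feng, Kao, Xu and Samworth. The lower bound covers losses chosen with knowledge of both the data and the true coefficients. We then construct a data-driven convex $M$-estimator that attains it, with leading constant one, by solving a sequence of linear programs. Both results are non-asymptotic and hold for every error distribution once $d$ exceeds a power of $\log n$. For fixed $d$ and general covariates, a single step of the method is antitonically efficient whenever the error density is uniformly continuous with finite antitonic information. This removes the regularity conditions of the existing theory.
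\end{abstract}

\section{Introduction}

Least squares can be far from optimal when regression errors are not Gaussian. Maximum likelihood needs the error distribution to be known, and even then it is generally a non-convex problem. It is therefore natural to ask for the best convex loss, and to ask whether it can be learned from the data.

Consider independent and identically distributed observations from the model
\begin{equation}\label{eq:model}
Y_i=X_i^\top\theta_0+\varepsilon_i,\qquad i=1,\dots,n,
\end{equation}
where $X_i\in\R^d$ has positive definite covariance matrix $\Sigma$ and is independent of $\varepsilon_i\sim P_0$. Any intercept is absorbed into the errors. A \emph{convex $M$-estimator} is given by
\begin{equation}\label{eq:M}
(\hat\mu,\hat\theta)\in\argmin_{\mu\in\R,\,\theta\in\R^d}\ \sum_{i=1}^n\ell(Y_i-\mu-X_i^\top\theta)
\end{equation}
for some convex $\ell\colon\R\to\R$. For fixed $d$, \citet[Theorem~2]{feng} showed that if $P_0$ has a uniformly continuous density $p_0$, then the smallest asymptotic covariance available from a fixed convex loss is $\Sigma^{-1}/i^*(p_0)$. The \emph{antitonic information} $i^*(p_0)$ is the second moment of the best decreasing approximation $\psi_0^*$ to the score function. Their Theorems~13 and~14 give a data-driven loss that attains this bound, under further conditions. These include finite Fisher information, a fractional moment, an integrability condition that forces the support of $p_0$ to be unbounded on both sides, and a restriction linking the covariates to truncation parameters.

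Our aim is to extend this theory to growing dimension and to arbitrary errors. Let $p_r$ be the density of $P_0*N(0,r^2)$. If an estimator has error $r$ in the norm $|\theta|_\Sigma:=(\theta^\top\Sigma\theta)^{1/2}$ and the covariates are Gaussian, then its out-of-sample residuals have density $p_r$, up to a shift. Replacing $p_0$ with $p_r$ in the fixed-dimensional formula suggests that the optimal error should solve
\begin{equation}\label{eq:fp}
r^2\,i^*(p_r)=\frac dn.
\end{equation}

In Section~\ref{sec:pop} we prove that this is correct for every $P_0$. The left-hand side of~\eqref{eq:fp} turns out to be increasing in $r$, so there is a single candidate for the optimal error. Theorem~\ref{thm:oracle} shows that, with high probability, the best of \emph{all} convex $M$-estimators has this error, after $d/n$ is multiplied by a factor $1+O\bigl((\log^6n/d)^{1/4}\bigr)$. The lower bound holds simultaneously over all convex losses, so it also applies to every data-driven choice of loss.

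In Section~\ref{sec:est} we treat $P_0$ as unknown. We estimate a loss from the spacings of held-out residuals, and minimise it by linear programming. For fixed $d$, Theorem~\ref{thm:fixed} shows that one such step attains the covariance $\Sigma^{-1}/i^*(p_0)$ with none of the further conditions above. For growing $d$, we iterate the step until an observable criterion is met. Our main result, Theorem~\ref{thm:main}, states that the output attains the error in~\eqref{eq:fp}, uniformly over all $P_0$, up to a remainder that is smaller than the initial error by more than any power of $n$. This covers $d\gg\log^9n$ up to $d\approx\kappa n$ for any $\kappa<1$. It also covers irregular errors, for which the optimal rate is faster than $\sqrt{d/n}$. All proofs are in the appendix (Section~\ref{sec:appendix}).

\subsection{Related work}

When $d/n\to\kappa\in(0,1)$, the limiting error of an $M$-estimator with a fixed convex loss solves a system of two equations \citep{elkaroui,donoho,tah,bk23}. \citet{bean} optimised this system over losses for a known log-concave error density, and obtained~\eqref{eq:fp} with the Fisher information in place of $i^*$. For other errors, the Fisher information gives a lower bound that need not be attained \citep{taheri}. For a fixed loss to which the system applies, combining it with \citet[Theorem~2]{feng} quickly gives the lower bound suggested by~\eqref{eq:fp}. The work here lies in attaining that bound, and in obtaining uniformity over losses, error distributions and the ratio $d/n$. \citet{celentano} studied the analogous limits of convex penalties, and suggested that losses might be treated similarly. On the adaptive side, \citet{bk25} tuned the scale of a given robust loss optimally in the proportional regime. We are not aware of a previous method that competes with all convex losses in that regime.

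\citet{compton} gave a polynomial-time estimator that adapts to symmetric log-concave errors, up to polylogarithmic factors in the sample size, and an inefficient one for mixtures of such errors. They compete with all estimators and allow sub-Gaussian covariates. We compete with convex $M$-estimators under Gaussian covariates, but allow every error distribution and lose only a factor $1+o(1)$.

Our estimators minimise the rank dispersion of \citet{jaeckel}, which is also a weighted composite quantile loss \citep{koenker}. Estimating rank scores from spacings goes back to \citet{hajek}, and \citet{vaneeden} monotonised such estimates for log-concave errors. \citet{tu} allowed non-monotone scores, for smooth positive error densities and $d$ growing polynomially more slowly than $n$. Our main tool for growing $d$ is the inequality of \citet{gordon}, used in the manner of \citet{tah}. Part~(b) of Proposition~\ref{prop:gordon} is close in spirit to the Wasserstein bounds of \citet{mz} for projections of Gaussian data.

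\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, and $\ipr{\cdot}{\cdot}$ and $\norm{\cdot}$ for the inner product and norm of $L^2(0,1)$. A vector $x\in\R^n$ is identified with the step function equal to $x_i$ on $((i-1)/n,i/n]$, so $\ipr xz=x^\top z/n$. Its increasing rearrangement is $x^\uparrow$. Monotonicity is meant in the weak sense. Let $\cA$ be the cone of increasing $a\in L^2(0,1)$ with $\int_0^1a=0$, and let $\cA_n:=\cA\cap\R^n$. We call elements of $\cA$ \emph{scores}. The least concave majorant of $J\colon[0,1]\to\R$ is $\cM J$, and $a_J:=-(\cM J)'$. The standard normal density and distribution function are $\phi$ and $\Phi$. Finally, $C,c>0$ are universal constants that may change from line to line, and $n\ge3$ throughout.

\section{The smoothed antitonic information}\label{sec:pop}

\subsection{Construction and basic properties}\label{subsec:construction}

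We first recall the theory of \citet[Lemma~1, Theorem~2 and Remark~3]{feng}, on the quantile scale. A uniformly continuous density $p_0$ with distribution function $F_0$ has a continuous \emph{density quantile function} $J_0:=p_0\circ F_0^{-1}$, which vanishes at $0$ and $1$ and satisfies $p_0=J_0\circ F_0$. Moreover,
\[
\psi_0^*=-a_{J_0}\circ F_0,\qquad i^*(p_0)=\norm{a_{J_0}}^2\le\norm{J_0'}^2=i(p_0),
\]
where the last two relations apply when $p_0$ is absolutely continuous, with Fisher information $i(p_0)$. For any continuous $J\ge0$ with $J(0)=J(1)=0$ and $a_J\in L^2(0,1)$, and any $a\in\cA$,
\begin{equation}\label{eq:var}
\int J\,da\le\ipr{a_J}{a},\qquad \int J\,da_J=\norm{a_J}^2,\qquad\text{so}\qquad\norm{a_J}=\max_{a\in\cA:\norm a\le1}\int J\,da.
\end{equation}
Indeed, $\int\cM J\,da=\ipr{a_J}a$ by integration by parts, and the measure $da_J$ is carried by $\{J=\cM J\}$.

Now let $P_0$ be arbitrary. For $r>0$, let $F_r$ and $J_r$ be the distribution function and density quantile function of $p_r$. Define
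\[
\cI(r):=r^2i^*(p_r),\qquad r_*(\kappa):=\inf\{r>0:\cI(r)\ge\kappa\},
\]
with $\inf\emptyset:=\infty$.

\begin{proposition}\label{prop:I}
\begin{enumerate}[label=(\alph*)]
\item The function $\cI$ takes values in $(0,1]$, is continuous and increasing, and tends to $1$ as $r\to\infty$. It is strictly increasing unless $P_0$ is a point mass. Hence $r_*$ is finite and continuous on $(0,1)$. It vanishes for $\kappa\le\cI(0+)$, and is otherwise the unique solution of $\cI(r)=\kappa$.
\item If $P_0$ has a uniformly continuous density $p_0$ with $i^*(p_0)<\infty$, then $r_*(\kappa)^2/\kappa\to1/i^*(p_0)$ as $\kappa\searrow0$.
\end{enumerate}
\end{proposition}

Part~(b) recovers the fixed-dimensional bound. The monotonicity in part~(a) is special to the antitonic information, since $r^2i(p_r)$ need not be monotone. It is what allows the iteration in Section~\ref{subsec:growing} to reach the optimum.

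\subsection{The error of the best convex \texorpdfstring{$M$}{M}-estimator}\label{subsec:oracle}

Write $e(\theta):=(Y_i-X_i^\top\theta)_{i=1}^n$. Call $v\in\R^n$ a \emph{certificate} for $\theta$ if $v\ne0$ and
\begin{equation}\label{eq:cert}
\sum_{i=1}^nv_i=0,\qquad\sum_{i=1}^nv_iX_i=0,\qquad(v_i-v_j)\{e_i(\theta)-e_j(\theta)\}\ge0\ \text{ for all }i,j.
\end{equation}
Let $\cE$ be the random set of all $\theta$ that have a certificate. Every solution of~\eqref{eq:M}, for every convex $\ell$, satisfies~\eqref{eq:cert} with $v_i\in\partial\ell(e_i(\hat\theta)-\hat\mu)$. This vector is non-zero unless all fitted residuals minimise $\ell$. That degenerate case must be excluded, since every $\theta$ minimises the loss $\ell\equiv0$. With this proviso, $\cE$ contains all convex $M$-estimators, however their losses were chosen.

For $a\in\cA_n\setminus\{0\}$, the \emph{rank estimator with scores $a$} is any minimiser of $\theta\mapsto D_a(e(\theta))$, where
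\[
D_a(e):=\ipr{a}{e^\uparrow}=\sum_{j=1}^{n-1}(a_{j+1}-a_j)\min_{\mu_j\in\R}\frac1n\sum_{i=1}^n\ell_{j/n}(e_i-\mu_j),\qquad \ell_u(z):=z(u-\Ind_{\{z<0\}}).
\]
It solves a linear program. It is also a convex $M$-estimator, for the loss $\sum_j(a_{j+1}-a_j)\ell_{j/n}(\cdot-\hat\mu_j)$ given by the optimal $\hat\mu_j$. Since $D_a$ is the support function of the convex hull of the permutations of $a$, a minimiser $\hat\theta$ has a \emph{dual vector} $v$ in this hull with
\begin{equation}\label{eq:dual}
\sum_{i=1}^nv_iX_i=0,\qquad\ipr{v}{e(\hat\theta)}=D_a(e(\hat\theta)).
\end{equation}
If $e(\hat\theta)$ is not constant, then $D_a(e(\hat\theta))>0$ and $v$ is a certificate. If it is constant and $n\ge d+2$, then any non-zero solution of the two equations in~\eqref{eq:cert} is a certificate. Thus rank estimators belong to $\cE$.

\begin{theorem}\label{thm:oracle}
There is a universal $C>0$ with the following property. Suppose that $X_1$ is Gaussian, that $n\ge d+2$ and that $\delta:=C(\log^6n/d)^{1/4}<1$. Then for every $P_0$, with probability at least $1-C/n$,
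\[
r_*\Bigl((1-\delta)\frac dn\Bigr)\le\inf_{\theta\in\cE}|\theta-\theta_0|_\Sigma\le r_*\Bigl((1+\delta)\frac dn\Bigr).
\]
If $r:=r_*((1+\delta)d/n)\in(0,\infty)$, then the upper bound holds for the rank estimator whose scores are the averages of $a_{J_r}$ over the intervals $((i-1)/n,i/n]$.
\end{theorem}

The idea of the proof is as follows. Let $v$ be a certificate for $\theta$, let $b:=v^\uparrow/\norm v$ and let $\rho:=|\theta-\theta_0|_\Sigma$. Two applications of Gordon's inequality show that $\rho$ nearly minimises a convex function with derivative $r\mapsto r\int J_r\,db-\sqrt{d/n}$. By~\eqref{eq:var}, this derivative is at most $\sqrt{\cI(r)}-\sqrt{d/n}$. Uniformity over losses costs only logarithmic factors, because the cone $\cA_n$ is small.

Some growth of $d$ is necessary. Let $d=1$, let the errors be continuous, and order the centred covariates by the errors. Then $\theta_0\in\cE$ unless their $n-1$ proper partial sums all have the same sign, which has probability $2/n$ by the cycle lemma.

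\subsection{Examples}

\begin{example}
If $P_0$ is log-concave, then so is $p_r$. Hence $i^*(p_r)=i(p_r)$, and~\eqref{eq:fp} is the equation of \citet{bean}. For $N(0,\sigma^2)$ errors, $r_*(\kappa)^2=\sigma^2\kappa/(1-\kappa)$, the risk of least squares. For uniform errors on $[-1,1]$, each endpoint contributes $\{1+o(1)\}c_0/(2r)$ to $i(p_r)$ as $r\to0$, where $c_0:=\int_\R\phi^2/\Phi$. So the optimal error is asymptotic to $d/(c_0n)$ when $\log^6n\ll d\ll n$.
\end{example}

\begin{example}
Suppose that each error is $0$ with probability $\alpha$, and is $N(0,1)$ otherwise. As $r\to0$, the function $rJ_r$ converges to a bump of height $\alpha\phi(0)$, centred at $1/2$ and supported on an interval of length $\alpha$. Applying~\eqref{eq:var} with sign scores, and bounding the bump above by a trapezium, gives
\[
\frac{2\alpha^2}{\pi}\le\cI(0+)\le\frac{2\alpha^2}{\pi(1-\alpha)}.
\]
Since $\alpha$ may depend on $n$ in Theorem~\ref{thm:oracle}, convex $M$-estimation has a sharp threshold at $\sqrt{\pi nd/2}$ noiseless observations when $\log^6n\ll d\ll n$. Below it, no element of $\cE$ equals $\theta_0$. Above it, the infimum of the error is zero. \citet[Theorem~4.6]{compton} proved failure below $c\sqrt{nd}$ for a small constant $c$ and a loss chosen independently of the data.
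\end{example}

\section{Semiparametric \texorpdfstring{$M$}{M}-estimation via spacings}\label{sec:est}

\subsection{Estimation of the optimal scores from direct observations}

By~\eqref{eq:var}, an estimate of a density quantile function with small relative error yields nearly optimal scores. No derivative has to be estimated. Given integers $k,K\ge2$ and a sample of size $m:=2kK$ with order statistics $Z_{(1)}\le\dots\le Z_{(m)}$, set
\begin{equation}\label{eq:Jtilde}
\tilde J(j/K):=\frac{1/K}{Z_{((2j+1)k)}-Z_{((2j-1)k)}},\qquad j=1,\dots,K-1.
\end{equation}
Put $\tilde J(0)=\tilde J(1)=0$, interpolate linearly, and let $\tilde a:=a_{\tilde J}$. Then $\tilde a\in\cA_N$ whenever $K$ divides $N$. The direction of $\tilde a$ does not depend on the location or scale of the sample, so no bandwidth is needed.

\subsection{Linear regression in fixed dimension}\label{subsec:fixed}

Use $m$ observations to compute a pilot estimator $\bar\theta$. Compute $\tilde a$ from the residuals of $\bar\theta$ on $m$ further observations. Let $N$ be the largest multiple of $K$ not exceeding $n-2m$, and let $\hat\theta$ be a rank estimator with scores $\tilde a$ based on $N$ of the remaining observations.

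\begin{theorem}\label{thm:fixed}
Let $d$ be fixed and $\E|X_1|^2<\infty$. Suppose that $P_0$ has a uniformly continuous density $p_0$ with $i^*(p_0)<\infty$. If $k/\log n\to\infty$, $K\to\infty$, $kK=o(n)$ and $\bar\theta\cvp\theta_0$, then $\norm{\tilde a}^2\cvp i^*(p_0)$ and
\[
\sqrt n(\hat\theta-\theta_0)=-\frac{\Sigma^{-1}}{i^*(p_0)\sqrt n}\sum_{i=1}^n(X_i-\E X_1)\psi_0^*(\varepsilon_i)+o_p(1)\cvd N_d\Bigl(0,\frac{\Sigma^{-1}}{i^*(p_0)}\Bigr).
\]
\end{theorem}

For instance, one may take $k=K=\lceil n^{1/3}\rceil$ and use the Wilcoxon estimator as the pilot. The latter is always consistent here: it minimises a convex $U$-statistic, and $\varepsilon_1-\varepsilon_2$ has a symmetric density that is continuous and positive at zero.

The conclusion is that of \citet[Theorem~14]{feng} for the slopes. Their separate estimation of the intercept uses a fixed loss, and we do not revisit it. The hypotheses on $P_0$ are now exactly those under which their Theorem~2 gives a non-zero variance bound. They allow Beta and Gamma densities with shape parameters above $2$, tails with no moment of any order, and densities with $i^*(p_0)<\infty=i(p_0)$.

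The symmetric case \citep[Theorem~13]{feng} follows as well. If $p_0$ is symmetric, multiply each pair $(X_i,Y_i)$ by an independent random sign. This preserves~\eqref{eq:model} and turns the covariance of the covariates into $\E(X_1X_1^\top)$, even if $X_1$ has a constant coordinate. The limiting covariance is then $\{\E(X_1X_1^\top)\}^{-1}/i^*(p_0)$.

\subsection{Linear regression in growing dimension}\label{subsec:growing}

When $d$ is proportional to $n$, the residuals of a pilot estimator do not have approximately the distribution $P_0$, so we iterate. Let
\[
\delta:=\Bigl(\frac{\log^9n}{d}\Bigr)^{1/13},\qquad k:=\Bigl\lceil\frac{\log^3n}{\delta^5}\Bigr\rceil,\qquad T:=\Bigl\lceil\frac{\log^2n}{\delta^2}\Bigr\rceil,\qquad K:=\Bigl\lfloor\frac{\delta n}{4kT}\Bigr\rfloor.
\]
Set aside $T$ folds of size $m=2kK$, numbered $0,\dots,T-1$. From the other observations, form a training fold whose size $N$ is the largest available multiple of $K$, so that $N\ge(1-\delta)n$. Let $\theta^{(0)}$ be a rank estimator on the training fold whose scores are the averages of $\Phi^{-1}$ over the intervals $((i-1)/N,i/N]$. For $t=0,\dots,T-1$, proceed as follows.
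\begin{enumerate}
\item \textbf{Score estimation}: Compute $\tilde J$ and $\tilde a$ from the residuals of $\theta^{(t)}$ on fold $t$. If a denominator in~\eqref{eq:Jtilde} vanishes, or if the training residuals are all equal, output $\hat\theta:=\theta^{(t)}$.
\item \textbf{Stopping rule}: Let $v$ be a dual vector for $\theta^{(t)}$ and let $b:=v^\uparrow/\norm v$. If
\begin{equation}\label{eq:stop}
\norm{\tilde a}\le(1+2\delta)\int\tilde J\,db,
\end{equation}
output $\hat\theta:=\theta^{(t)}$.
\item \textbf{Refitting}: Let $\theta^{(t+1)}$ be a rank estimator with scores $\tilde a$ on the training fold.
\end{enumerate}
If the procedure never stops, output $\hat\theta:=\theta^{(T)}$. The alternation follows the general scheme of \citet[Section~3.2]{feng}. By~\eqref{eq:var}, condition~\eqref{eq:stop} says that the realised scores $b$ are already nearly optimal for the out-of-sample residuals. The procedure uses no knowledge of $P_0$ or $\Sigma$.

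\begin{theorem}\label{thm:main}
There are universal $C,c>0$ with the following property. Suppose that $X_1$ is Gaussian, that $d\le n$ and that $\delta=(\log^9n/d)^{1/13}\le c$. Then for every $P_0$, with probability at least $1-C/n$,
\[
|\hat\theta-\theta_0|_\Sigma\le\max\Bigl\{r_*\Bigl((1+8\delta)\frac dn\Bigr),\ n^{-1/(200\delta)}\,|\theta^{(0)}-\theta_0|_\Sigma\Bigr\}.
\]
\end{theorem}

Apart from the second term, $\hat\theta$ is therefore as accurate as an oracle that sees $\{1-O(\delta)\}n$ observations, knows $\theta_0$, and selects the best convex loss. That term reflects the finite number of iterations; it is needed because $r_*$ may be zero.

\begin{corollary}\label{cor:asymp}
Let $P_0$ be fixed and $X_1$ be Gaussian. Suppose that $d/\log^9n\to\infty$ and $d/n\to\kappa\in[0,1)$. Let $\rho_n$ denote either $|\hat\theta-\theta_0|_\Sigma$ or $\inf_{\theta\in\cE}|\theta-\theta_0|_\Sigma$.
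\begin{enumerate}[label=(\alph*)]
\item If $\kappa>0$, then $\rho_n\cvp r_*(\kappa)$.
\item If $\kappa=0$ and $P_0$ has a uniformly continuous density with $i^*(p_0)<\infty$, then $n\rho_n^2/d\cvp1/i^*(p_0)$.
\end{enumerate}
\end{corollary}

Part~(b) shows that antitonic efficiency can be attained up to $d=o(n)$, and that no data-driven convex loss can improve on it in this range.

\section{Discussion}

The antitonic information, evaluated after smoothing at the scale of the estimation error, describes the limits of convex $M$-estimation well beyond fixed dimension. Several questions remain. Theorems~\ref{thm:oracle} and~\ref{thm:main} use Gaussianity of the covariates, and we have not proved universality. Our adaptive results do not cover $d\to\infty$ with $d=O(\log^9n)$. The constants and exponents have not been optimised, and we make no claim about the tuning in Section~\ref{subsec:growing} at moderate sample sizes. Finally, our optimality statements concern convex losses; when $p_r$ is not log-concave, other estimators may do better.

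\section{Appendix}\label{sec:appendix}

Throughout, we write
\[
\Lambda:=\log n,\quad \uu:=\min(u,1-u),\quad \omega(t):=t\sqrt{2\log(e/t)},\quad y_r:=rJ_r,\quad\Gamma_a(r):=\int y_r\,da.
\]
The function $\omega$ is increasing and concave on $[0,1]$, with $\omega'\in L^2(0,1)$. If $H\ge0$ is absolutely continuous with $H(0)=H(1)=0$ and $H'\in L^2(0,1)$, then
\begin{equation}\label{eq:parts}
\int H\,da=-\ipr{H'}{a}\le\norm{H'}\,\norm a
\end{equation}
for increasing $a\in L^2(0,1)$. The boundary terms vanish because $H(u)=o(\uu^{1/2})$ and $a(u)=o(\uu^{-1/2})$.

\subsection{Proofs for Section~\ref{subsec:construction}}

\begin{lemma}\label{lem:y}
Let $\varepsilon\sim P_0$ and $g\sim N(0,1)$ be independent.
\begin{enumerate}[label=(\alph*)]
\item We have $y_r(u)=-\E\bigl(g\Ind_{\{\varepsilon+rg\le F_r^{-1}(u)\}}\bigr)$, $\norm{y_r'}\le1$ and $|y_r(u)-y_r(u')|\le\omega(|u-u'|)$. In particular, $y_r(u)\le\omega(\uu)$.
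\item If $0<s<r$, then $y_r^{r^2/s^2}\le y_s\le y_r$. The second inequality is strict on $(0,1)$ unless $P_0$ is a point mass.
\end{enumerate}
\end{lemma}

The monotonicity in~(b) is an instance of the dispersive ordering of \citet{lt}. The use of Jensen's inequality in its proof is as in \citet{jz}.

\begin{proof}
(a) We have $-\E(g\Ind_{\{\varepsilon+rg\le z\}})=\E\phi((z-\varepsilon)/r)=rp_r(z)$. Hence $-y_r'(u)=\E\{g\mid F_r(\varepsilon+rg)=u\}$, which has norm at most $1$. For an event $A$ and $\lambda\in\R$, Jensen's inequality gives $\exp\{\lambda\E(g\mid A)\}\le e^{\lambda^2/2}/\Pr(A)$. Optimising over $\lambda$ yields $|\E(g\Ind_A)|\le\omega(\Pr(A))$, and the modulus of continuity follows.

(b) Fix $u\in(0,1)$ and put $\lambda:=1/r$. Let $x$ solve $\E\Phi(x-\lambda\varepsilon)=u$, and let $V:=x-\lambda\varepsilon$, so that $y:=y_r(u)=\E\phi(V)$. Write $\E^*$ for expectation with weights $\phi(V)/y$. Differentiation under the integral is permitted, because $\varepsilon\phi(V)$ and $\varepsilon V\phi(V)$ are bounded uniformly in $\varepsilon$, locally in $(x,\lambda)$. It gives $dx/d\lambda=\E^*\varepsilon$, and then $dy/d\lambda=-y\Var^*(V)/\lambda$. Thus
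\[
r\,\partial_r\log y=\Var^*(V)\ge0,
\]
with strict inequality unless $P_0$ is a point mass. Also $\exp(\E^*V^2/2)\le\E^*e^{V^2/2}\le1/y$, so $r\,\partial_r\log y\le2\log(1/y)$. Hence $r^2\log(1/y_r(u))$ is increasing in $r$, which is the first inequality.
\end{proof}

\begin{lemma}\label{lem:stable}
\begin{enumerate}[label=(\alph*)]
\item Let $B\ge0$ be continuous and concave, with $B(0)=B(1)=0$ and $B'\in L^2(0,1)$. If $H_n$ are continuous, $|H_n|\le B$ and $\norm{H_n}_\infty\to0$, then $\sup_{a\in\cA:\norm a\le1}\int|H_n|\,da\to0$.
\item Let $\varepsilon$ have a uniformly continuous density $p_0$, and let $\xi_n\cvp0$ be independent of $\varepsilon$. Then the density quantile functions $J^{(n)}$ of $\varepsilon+\xi_n$ satisfy $J^{(n)}\le\cM J_0$ and $\norm{J^{(n)}-J_0}_\infty\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply~\eqref{eq:parts} to $\min(B,\norm{H_n}_\infty)$, whose derivative tends to zero in $L^2(0,1)$.

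(b) Let $p^{(n)}$ and $F^{(n)}$ be the density and distribution function of $\varepsilon+\xi_n$. By Jensen's inequality,
\[
p^{(n)}(z)=\E J_0\bigl(F_0(z-\xi_n)\bigr)\le\cM J_0\bigl(F^{(n)}(z)\bigr).
\]
Moreover, $p^{(n)}=J^{(n)}\circ F^{(n)}$ converges uniformly to $J_0\circ F_0$, and $F^{(n)}\to F_0$ uniformly. The second claim follows because $J_0$ is uniformly continuous.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:I}]
(a) By~\eqref{eq:var} and Lemma~\ref{lem:y}(a),
\begin{equation}\label{eq:Imax}
\sqrt{\cI(r)}=\max_{a\in\cA:\norm a=1}\Gamma_a(r)\le1.
\end{equation}
The monotonicity claims now follow from Lemma~\ref{lem:y}(b). That lemma also shows that $r\mapsto y_r$ is continuous pointwise, and hence in the supremum norm by equicontinuity. Since $y_r$ is the density quantile function of $g+\varepsilon/r$, Lemma~\ref{lem:stable}(b) shows that $y_r\to\phi\circ\Phi^{-1}$ uniformly as $r\to\infty$. This limit is concave with derivative $-\Phi^{-1}$, which has norm $1$. Lemma~\ref{lem:stable}(a) with $B(u)=\omega(\uu)$ gives the continuity of $\cI$ and its limit. The claims about $r_*$ follow; for a point mass, $\cI\equiv1$ and $r_*\equiv0$ on $(0,1)$.

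(b) By Lemma~\ref{lem:stable} with $B=\cM J_0$, and~\eqref{eq:var}, we have $\cI(r)/r^2\to i^*(p_0)\in(0,\infty)$ as $r\to0$. So $r_*(\kappa)\to0$ as $\kappa\searrow0$, and $\cI(r_*(\kappa))=\kappa$.
\end{proof}

\subsection{Proofs for Section~\ref{subsec:oracle}}\label{subsec:gauss}

So that the results also apply to a training fold, we work with $N\in[n/2,n]$ observations and put $\kappa:=d/N$, where $d\le n$. We may assume that $n$ exceeds a universal constant. Write $X_i=\E X_1+\Sigma^{1/2}G_i$, and let $G\in\R^{N\times d}$ have rows $G_i^\top$. With $h:=\Sigma^{1/2}(\theta-\theta_0)$, the vector $e(\theta)$ differs from $\varepsilon-Gh$ by a constant, which affects neither $D_a$ nor certificates. Certificates and dual vectors satisfy $G^\top v=0$.

Define $f(u):=\min(\uu^{1/2},n^{1/4}\uu^{3/4})$, so that $f(u)=\uu^{1/2}$ when $\uu\ge1/n$. For $a\in\cA$ and $t\in[1/n,1]$,
\begin{equation}\label{eq:env}
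\int f\,da\le C\sqrt\Lambda\,\norm a,\qquad\min\{\omega(\uu),\omega(t)\}\le C\sqrt{t\Lambda}\,f(u).
\end{equation}
The first bound follows from~\eqref{eq:parts} and $\norm{f'}^2\le C\Lambda$. For the second, use $\omega(x)\le Cx\sqrt\Lambda$ for $x\ge1/n$, and $\omega(x)\le Cx^{3/4}n^{-1/4}\sqrt\Lambda$ for $x<1/n$.

Let $g\sim N_N(0,I)$ be independent of the data. Let $g^{[t]}$ list the coordinates of $g$ in increasing order of $\varepsilon+tg$. Then $(\varepsilon+tg)^\uparrow=\varepsilon^\uparrow+\int_0^tg^{[s]}\,ds$, since ties occur for only finitely many $s$, almost surely. Hence
\[
q(t):=\E\{(\varepsilon+tg)^\uparrow\mid\varepsilon\}=\varepsilon^\uparrow+\int_0^t\dot q(s)\,ds,\qquad\text{where }\dot q(s):=\E(g^{[s]}\mid\varepsilon).
\]

\begin{lemma}\label{lem:mono}
Let $a^\circ$ be the projection of $\dot q(r)$ onto $\cA_N$. Then $q(s)-\lambda sa^\circ$ is an increasing vector whenever $0<s\le r$ and $0\le\lambda\le1$.
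\end{lemma}

\begin{proof}
Condition on $\varepsilon$ and on $z:=(\varepsilon+tg)^\uparrow$. The permutation $\pi$ with $z_i=\varepsilon_{\pi(i)}+tg_{\pi(i)}$ has probability proportional to $\exp(\sum_iz_i\varepsilon_{\pi(i)}/t^2)$. Of two permutations that differ by exchanging $\pi(i)$ and $\pi(i+1)$, one with $\varepsilon_{\pi(i)}\le\varepsilon_{\pi(i+1)}$ is at least as likely as the other. Therefore $q_i(t)-t\dot q_i(t)=\E(\varepsilon_{\pi(i)}\mid\varepsilon)$ is increasing in $i$.

Write $\nabla x:=x_{i+1}-x_i$ for a fixed $i$. We have shown that $t\nabla\dot q(t)\le\nabla q(t)$, so $\nabla q(t)/t$ is decreasing in $t$. The vector $\dot q(r)$ has mean zero, so $a^\circ$ is its isotonic regression. If $\nabla a^\circ>0$, then $i$ ends one block of the regression and $i+1$ begins the next, whence $\dot q_i(r)\le a_i^\circ$ and $\dot q_{i+1}(r)\ge a^\circ_{i+1}$. In all cases, therefore,
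\[
\nabla a^\circ\le\max\{\nabla\dot q(r),0\}\le\nabla q(r)/r\le\nabla q(s)/s.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:gordon}
Let $\eta:=C_0\Lambda^2/\sqrt N$ for a sufficiently large universal $C_0$. With probability at least $1-Cn^{-3}$, the following hold for all $b\in\cA_N$, $t>0$ and $h\in\R^d$, and all $v\in\R^N$ with $\sum_iv_i=0$ and $G^\top v=0$:
\begin{enumerate}[label=(\alph*)]
\item $|\ipr{b}{\dot q(t)}-\Gamma_b(t)|\le\eta\norm b$;
\item $D_b(\varepsilon-Gh)\ge\ipr{b}{q(|h|)}-(\sqrt\kappa+\eta)|h|\,\norm b$;
\item $\ipr v\varepsilon\le\ipr{v^\uparrow}{q(t)}-(\sqrt\kappa-\eta)t\norm v$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\mathsf P_N$ be the empirical distribution of the pairs $(\varepsilon_i,g_i)$, let $\mathsf P$ be their common law, and let $\bar g:=N^{-1}\sum_ig_i$. Intersections of two half-planes form a class of finite VC dimension. By the relative deviation inequalities for such classes \citep[Theorem~5.1]{bbl} and Gaussian tail bounds, there is an event $\Omega$ of probability at least $1-Cn^{-6}$ on which $\max_i|g_i|\le4\sqrt\Lambda$, $|\bar g|\le4\sqrt{\Lambda/N}$ and
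\begin{equation}\label{eq:vc}
|\mathsf P_N(A)-\mathsf P(A)|\le C\bigl\{\sqrt{\mathsf P_N(A)\Lambda/N}+\Lambda/N\bigr\}
\end{equation}
for all $A$ in this class.

Work on $\Omega$, and take any $t>0$ for which $\varepsilon+tg$ has no ties. For $u=j/N\in[1/N,1/2]$, choose a half-plane $A=\{\varepsilon+tg\le z\}$ with $\mathsf P_N(A)=u$. For subsets of $A$, the bound in~\eqref{eq:vc} is at most $C\Lambda\sqrt{u/N}$. Apply it to $A\cap\{g>x\}$ and $A\cap\{g<-x\}$, and integrate over $x\in[0,4\sqrt\Lambda]$. The range $x>4\sqrt\Lambda$ contributes at most $n^{-8}$, so
\[
|\mathsf P_N(g\Ind_A)-\mathsf P(g\Ind_A)|\le C\Lambda^{3/2}\sqrt{u/N}.
\]
By Lemma~\ref{lem:y}(a) and~\eqref{eq:vc}, the quantity $-\mathsf P(g\Ind_A)=y_t(\mathsf P(A))$ is within $C\Lambda^{3/2}\sqrt{u/N}$ of $y_t(u)$. Using complementary half-planes for $u>1/2$, we obtain
\[
\Bigl|u\bar g-\int_0^ug^{[t]}-y_t(u)\Bigr|\le C\Lambda^{3/2}N^{-1/2}f(u)\qquad\text{for }u=1/N,\dots,(N-1)/N.
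\]
For $b\in\cA_N$, summation by parts gives $\ipr b{g^{[t]}}=\int(u\bar g-\int_0^ug^{[t]})\,db(u)$. So by~\eqref{eq:env},
\begin{equation}\label{eq:conc}
|\ipr b{g^{[t]}}-\Gamma_b(t)|\le\eta_1\norm b\quad\text{on }\Omega,\qquad\eta_1:=C\Lambda^2/\sqrt N.
\end{equation}

Call $\varepsilon$ \emph{good} if $\Pr(\Omega^c\mid\varepsilon)\le n^{-3}$. By Markov's inequality, this fails with probability at most $Cn^{-3}$. Fix a good $\varepsilon$. For $\norm b=1$ and each $t>0$,
\[
|\ipr b{\dot q(t)}-\Gamma_b(t)|\le\eta_1+\E\{(\norm g+1)\Ind_{\Omega^c}\mid\varepsilon\}\le\eta_1+2n^{-3/2}\le2\eta_1.
\]
This proves~(a). Integrating it and~\eqref{eq:conc} in $t$ also shows that, on $\Omega$,
\begin{equation}\label{eq:sortconc}
|D_b(\varepsilon+tg)-\ipr b{q(t)}|\le3\eta_1t\norm b\qquad\text{for all }t\ge0,\ b\in\cA_N.
\end{equation}

(b,\,c) We use \citet[Theorem~1.1]{gordon}. Suppose that finite centred Gaussian arrays satisfy $\E\mathsf X_{ij}\mathsf X_{lk}\ge\E\mathsf Y_{ij}\mathsf Y_{lk}$, with equality when $i=l$. Then for any constants $\lambda_{ij}$,
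\[
\Pr\Bigl(\bigcap_i\bigcup_j\{\mathsf X_{ij}\ge\lambda_{ij}\}\Bigr)\ge\Pr\Bigl(\bigcap_i\bigcup_j\{\mathsf Y_{ij}\ge\lambda_{ij}\}\Bigr).
\]
By monotone convergence, $i$ may range over a countable set. In our applications $j$ has a finite range and all terms are continuous in $i$, so $i$ may range over a subset of Euclidean space.

Keep a good $\varepsilon$ fixed. With independent $g_0\sim N(0,1)$ and $g'\sim N_d(0,I)$, set
\[
\mathsf X(h,v):=\ipr v{Gh}+\frac{g_0|h|\,\norm v}{\sqrt N},\qquad\mathsf Y(h,v):=|h|\ipr vg+\frac{\norm v\,h^\top g'}{\sqrt N}.
\]
The covariance of $\mathsf X$ at $(h,v)$ and $(h',v')$ exceeds that of $\mathsf Y$ by
\[
N^{-1}\bigl(\norm v\norm{v'}-\ipr v{v'}\bigr)\bigl(|h||h'|-h^\top h'\bigr)\ge0,
\]
and this vanishes if $h=h'$ or $v=v'$. With conditional probability at least $1-Cn^{-3}$, we have~\eqref{eq:sortconc} and $\bigl||g'|-\sqrt d\bigr|\le C\sqrt\Lambda$. Call this event $\Omega'$.

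For~(b), take $i=(h,b)$ and let $j=\pi$ range over permutations. On $\Omega'$, for all $(h,b)$,
\[
\max_\pi\{\ipr{b_\pi}\varepsilon+\mathsf Y(-h,b_\pi)\}\ge D_b(\varepsilon+|h|g)-\frac{|h|\,\norm b\,|g'|}{\sqrt N}\ge\ipr b{q(|h|)}-(\sqrt\kappa+4\eta_1)|h|\,\norm b.
\]
By Gordon's inequality, the same bound holds for $\mathsf X$ with at least the same probability. Its left-hand side is then $D_b(\varepsilon-Gh)+g_0|h|\norm b/\sqrt N$.

For~(c), take $i=(v,t)$ with $\sum_lv_l=0$, and let $j=z$ range over a finite $(1/n)$-net of the unit sphere in $\R^d$. On $\Omega'$, for all $(v,t)$,
\begin{align*}
\max_z\{\mathsf Y(tz,-v)-\ipr v\varepsilon\}&\ge-D_{v^\uparrow}(\varepsilon+tg)+\frac{t\norm v(1-1/n)|g'|}{\sqrt N}\\
&\ge-\ipr{v^\uparrow}{q(t)}+(\sqrt\kappa-4\eta_1)t\norm v.
\end{align*}
Again the bound transfers to $\mathsf X$. When $G^\top v=0$, its left-hand side becomes $g_0t\norm v/\sqrt N-\ipr v\varepsilon$. Since $|g_0|\le3\sqrt\Lambda$ with probability at least $1-2n^{-3}$, both claims follow.
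\end{proof}

For the next two lemmas, fix $\delta\in(0,1]$ and put
\[
\gamma:=\frac{\delta}{200\Lambda},\qquad\zeta:=\frac{\delta^2}{10^4\Lambda}.
\]
We work on the event of Proposition~\ref{prop:gordon} and assume that
\begin{equation}\label{eq:small}
\eta\le\zeta\sqrt\kappa,\qquad\text{that is,}\qquad d\ge(10^4C_0)^2\Lambda^6\delta^{-4}.
\end{equation}
By Lemma~\ref{lem:y}(b), $\Gamma_b$ is increasing. It also cannot increase quickly. For $0<x\le1/4$ we have $(1-x)^{-2}\le1+4x$, so $y_{(1-x)r}\ge y_r^{1+4x}\ge(1-8x\Lambda)y_r-n^{-2}$, on considering separately whether $y_r\ge n^{-2}$. If $b\in\cA_N$ and $\norm b=1$, then $\int db\le2\sqrt N$, and hence
\begin{equation}\label{eq:reg}
\Gamma_b((1-x)r)\ge(1-8x\Lambda)\Gamma_b(r)-\eta.
\end{equation}

\begin{lemma}\label{lem:calib}
Let $\theta$ have certificate $v$, and let $b:=v^\uparrow/\norm v$ and $\rho:=|\theta-\theta_0|_\Sigma$. If $\rho>0$, then $|\Gamma_b(\rho)-\sqrt\kappa|\le\delta\sqrt\kappa/10$. If $\rho=0$, then $\Gamma_b(s)\ge(1-\delta/10)\sqrt\kappa$ for all $s>0$.
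\end{lemma}

\begin{proof}
Assume that $\norm v=1$. By~\eqref{eq:cert}, $D_b(\varepsilon-Gh)=\ipr v{\varepsilon-Gh}=\ipr v\varepsilon$. Parts~(b) and~(c) of Proposition~\ref{prop:gordon} give $\ipr b{q(\rho)-q(s)}-\sqrt\kappa(\rho-s)\le\eta(\rho+s)$ for all $s>0$. By part~(a),
\[
\int_s^\rho\{\Gamma_b(t)-\sqrt\kappa\}\,dt\le2\eta\max(\rho,s),
\]
where the integral is signed. If $\rho=0$, this yields $\Gamma_b(s)\ge\sqrt\kappa-2\eta$. If $\rho>0$, take $s=(1-\gamma)\rho$ and $s=\rho/(1-\gamma)$ in turn. Since $2\eta/\gamma\le\delta\sqrt\kappa/25$, we obtain
\[
\Gamma_b((1-\gamma)\rho)\le(1+\delta/25)\sqrt\kappa,\qquad\Gamma_b(\rho/(1-\gamma))\ge(1-\delta/25)\sqrt\kappa.
\]
The result follows from~\eqref{eq:reg}, because $8\gamma\Lambda=\delta/25$.
\end{proof}

\begin{lemma}\label{lem:contract}
Suppose that $\cI(r)\ge(1+\delta)^2\kappa$, and that $a\in\cA_N$ satisfies $\norm a=1$ and $\Gamma_a(r)\ge(1-\zeta)\sqrt{\cI(r)}$. Then every rank estimator $\theta$ with scores $a$ satisfies $\rho:=|\theta-\theta_0|_\Sigma\le(1-\gamma)r$.
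\end{lemma}

\begin{proof}
Let $s:=(1-2\gamma)r$. We may assume that $\rho>s$. Let $a^\circ$ be as in Lemma~\ref{lem:mono}. By the properties of projections onto cones, Proposition~\ref{prop:gordon}(a) and~\eqref{eq:Imax},
\[
(1-2\zeta)\sqrt{\cI(r)}\le\ipr a{\dot q(r)}\le\ipr a{a^\circ}\le\norm{a^\circ}=\max_{b\in\cA_N:\norm b\le1}\ipr b{\dot q(r)}\le(1+\zeta)\sqrt{\cI(r)}.
\]
Thus $\ipr a{a^\circ}/\norm{a^\circ}\ge1-3\zeta$ and $\norm{a^\circ}\ge\sqrt\kappa$. By Lemma~\ref{lem:mono}, the vector $x:=q(s)-s\sqrt\kappa\,a^\circ/\norm{a^\circ}$ is increasing.

Let $v$ be a dual vector. It is a convex combination of permutations of $a$, so $\norm v\le1$ and $\ipr{v^\uparrow}x\le\ipr ax$. By~\eqref{eq:dual}, Proposition~\ref{prop:gordon}(b,\,c) and the Cauchy--Schwarz inequality,
\begin{align*}
\ipr a{q(\rho)}-(\sqrt\kappa+\eta)\rho\le D_a(\varepsilon-Gh)=\ipr v\varepsilon&\le\ipr{v^\uparrow}{q(s)}-s\sqrt\kappa\,\norm v+\eta s\\
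&\le\ipr{v^\uparrow}x+\eta s\le\ipr a{q(s)}-(1-3\zeta)s\sqrt\kappa+\eta s.
\end{align*}
By Proposition~\ref{prop:gordon}(a) and the monotonicity of $\Gamma_a$, it follows that
\[
(\rho-s)\{\Gamma_a(s)-\sqrt\kappa-2\eta\}\le5\zeta\sqrt\kappa\,s.
\]
By~\eqref{eq:reg}, $\Gamma_a(s)\ge(1-2\delta/25)(1-\zeta)(1+\delta)\sqrt\kappa-\eta$, so the term in braces is at least $\delta\sqrt\kappa/2$. Hence $\rho\le(1+10\zeta/\delta)s\le(1+\gamma)(1-2\gamma)r\le(1-\gamma)r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Take $N=n$, and apply the preceding lemmas with $\delta/3$ in place of $\delta$. Condition~\eqref{eq:small} holds if $C$ is large enough.

Let $\theta\in\cE$ have error $\rho$. By Lemma~\ref{lem:calib} and~\eqref{eq:Imax}, either $\rho>0$ and $\cI(\rho)\ge(1-\delta)\kappa$, or $\rho=0$ and $\cI(s)\ge(1-\delta)\kappa$ for all $s>0$. In both cases $\rho\ge r_*((1-\delta)\kappa)$.

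Now take any $r$ with $\cI(r)\ge(1+\delta)\kappa\ge(1+\delta/3)^2\kappa$. Let $a:=a_{J_r}/\norm{a_{J_r}}$, and let $\bar a\in\cA_n$ consist of its averages over the intervals $((i-1)/n,i/n]$. Let $\bar y$ interpolate $y_r$ linearly between the points $i/n$. By~\eqref{eq:parts}, $\Gamma_{\bar a}(r)=\int\bar y\,da$. By Lemma~\ref{lem:y}(a) and the concavity of $\omega$, we have $|\bar y(u)-y_r(u)|\le\min\{\omega(\uu),\omega(1/n)\}$. So by~\eqref{eq:env},
\[
\Gamma_{\bar a}(r)\ge\sqrt{\cI(r)}-C\Lambda/\sqrt n\ge\sqrt{\cI(r)}-\eta\ge(1-\zeta)\sqrt{\cI(r)}.
\]
Since $\norm{\bar a}\le1$, Lemma~\ref{lem:contract} applies to $\bar a/\norm{\bar a}$. The corresponding rank estimator belongs to $\cE$ and has error at most $r$. Taking the infimum over $r$ gives the upper bound. The last claim follows because $\cI$ is continuous.
\end{proof}

\subsection{Proofs for Section~\ref{sec:est}}

\begin{lemma}\label{lem:spacings}
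Let $\tilde J$ be computed from $m\le n$ independent observations with a uniformly continuous density, whose density quantile function is $J$. Suppose that $k\ge C\Lambda$, and write $u_j:=j/K$. With probability at least $1-n^{-3}$, for all $j=1,\dots,K-1$,
\[
\tilde J(u_j)=(1+\nu_j)J(u_j'),\quad\text{where}\quad|\nu_j|\le C\sqrt{\Lambda/k}\le\tfrac12\quad\text{and}\quad|u_j'-u_j|\le\sqrt{\uu_j/K}\le\uu_j.
\]
If the density is a translate of $p_r$, then on the same event, for all $a\in\cA$,
\begin{equation}\label{eq:esterr}
\Bigl|r\int\tilde J\,da-\Gamma_a(r)\Bigr|\le C\sqrt{\Lambda/k}\;\Gamma_a(r)+C\Lambda K^{-1/2}\norm a.
\end{equation}
\end{lemma}

\begin{proof}
Let $U_{(i)}$ be the distribution function evaluated at $Z_{(i)}$. These uniform order statistics can be represented as normalised partial sums of $m+1$ standard exponential variables. By Bernstein's inequality, with probability at least $1-n^{-3}$, every sum of $l\ge k$ consecutive terms is within $C\sqrt{l\Lambda}$ of $l$. On this event,
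\[
U_{((2j+1)k)}-U_{((2j-1)k)}=\frac{1+O(\sqrt{\Lambda/k})}K,\qquad\Bigl|U_{((2j\pm1)k)}-u_j\mp\frac1{2K}\Bigr|\le C\sqrt{\frac{\Lambda\,\uu_j}{kK}}.
\]
By the mean value theorem, the ratio of this uniform spacing to the denominator in~\eqref{eq:Jtilde} equals $J(u_j')$, for some $u_j'$ between the two uniform order statistics. The first claim follows, since $\uu_j\ge1/K$.

For the second claim, suppose first that $\uu\ge1/K$. If $u_j$ is either grid point adjacent to $u$, then $|u_j'-u|\le3\sqrt{\uu/K}$. So $|y_r(u'_j)-y_r(u)|\le C\sqrt{\Lambda\uu/K}$ by Lemma~\ref{lem:y}(a), and
\[
|r\tilde J(u)-y_r(u)|\le C\sqrt{\Lambda/k}\;y_r(u)+C\sqrt{\Lambda/K}\,f(u).
\]
If $\uu<1/K$, then $y_r(u)\le\omega(\uu)$ and $r\tilde J(u)\le2K\uu\,\omega(2/K)\le C\uu\sqrt\Lambda$. Both are at most $C\sqrt{\Lambda/K}f(u)$, so the same bound holds. Integrating and using~\eqref{eq:env} gives~\eqref{eq:esterr}.
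\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:fixed}}

Write $a^*:=a_{J_0}$ and $i^*:=\norm{a^*}^2$. The proof uses the classical linearisation of rank statistics \citep{jureckova,jaeckel}. Without finite Fisher information, the usual contiguity argument is unavailable for the errors themselves. In Step~3 we apply it instead to less dispersed errors, whose Fisher information is $i^*$.

\medskip\noindent\textbf{Step 1: consistency of the scores.}
Given $\bar\theta$, the held-out residuals are independent copies of $\varepsilon_1-X_1^\top(\bar\theta-\theta_0)$. By Lemmas~\ref{lem:stable}(b) and~\ref{lem:spacings}, $\norm{\tilde J-J_0}_\infty\cvp0$. In Lemma~\ref{lem:spacings} we have $u_j'\le2u_j$ and $1-u_j'\le2(1-u_j)$, so $\cM J_0(u_j')\le2\cM J_0(u_j)$ by concavity. Hence $\tilde J\le3\cM J_0$ with probability tending to one. Lemma~\ref{lem:stable}(a) now gives
\[
\sup_{a\in\cA:\norm a\le1}\Bigl|\int(\tilde J-J_0)\,da\Bigr|\cvp0.
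\]
By~\eqref{eq:var}, both $\norm{\tilde a}^2$ and $\int J_0\,d\tilde a$ converge in probability to $i^*$, and
\[
\norm{\tilde a-a^*}^2\le\norm{\tilde a}^2+i^*-2\int J_0\,d\tilde a\cvp0.
\]
The scores are independent of the last $N$ observations. By conditioning and passing to subsequences, it suffices to treat deterministic $a_n\in\cA_N$ with $\norm{a_n-a^*}\to0$ and $\int J_0\,da_n\to i^*$.

Fix $s\in\R^d$, and put $\xi_i:=(X_i-\E X_1)^\top s$ and $\sigma^2:=s^\top\Sigma s$. Let $R_i(t)$ be the rank of $\varepsilon_i-t\xi_i/\sqrt N$, and let $R_i:=R_i(0)$. For increasing $b\in\R^N$, define $S_b(t):=N^{-1/2}\sum_i\xi_ib_{R_i(t)}$ and
\begin{align}
\Delta_b&:=N\bigl\{\ipr b{(\varepsilon-\xi/\sqrt N)^\uparrow}-\ipr b{\varepsilon^\uparrow}\bigr\}+S_b(0)\notag\\
&\phantom{:}=\int_0^1\{S_b(0)-S_b(t)\}\,dt=\max_\pi\sum_{i=1}^N(b_{\pi(i)}-b_{R_i})\Bigl(\varepsilon_i-\frac{\xi_i}{\sqrt N}\Bigr)\ge0.\label{eq:Delta}
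\end{align}
Here $\Delta_b$ is additive in $b$, and $S_b$ is decreasing in $t$ by convexity. We show that $\Delta_{a_n}\cvp\sigma^2i^*/2$.

\medskip\noindent\textbf{Step 2: bounded scores.}
Let $W_j(t):=N^{-1/2}\sum_i\xi_i\Ind_{\{R_i(t)\le j\}}$. We claim that
\[
\Xi_N:=\sup_t\max_{j<N}|W_j(t)-W_j(0)-t\sigma^2J_0(j/N)|\cvp0,
\]
where the supremum is over those $t\in[0,1]$ that produce no ties. The functions $f_{\tau,z}(\xi,\varepsilon):=\xi\Ind_{\{\varepsilon-\tau\xi\le z\}}$ are products of a fixed square-integrable function with indicators of half-planes. They therefore form a Donsker class \citep[Lemma~2.6.18 and Theorem~2.5.2]{vdvw}. Let $\mathbb G_N$ denote the empirical process, and let $z_j(t)$ be the $j$th smallest of the values $\varepsilon_i-t\xi_i/\sqrt N$. Then $W_j(t)$ is the value at $z=z_j(t)$ of
\[
\mathbb G_Nf_{t/\sqrt N,z}+\sqrt N\,\E\{\xi_1F_0(z+t\xi_1/\sqrt N)\}.
\]
Since $\E\xi_1=0$ and $p_0$ is bounded and uniformly continuous, the second term is $t\sigma^2J_0(F_0(z))+o(1)$, uniformly in $z$ and $t$. By the Glivenko--Cantelli theorem for half-planes, $F_0(z_j(t))-j/N\cvp0$ uniformly in $j$ and $t$. Also
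\[
\E(f_{\tau,z}-f_{0,z'})^2\le\sigma^2|F_0(z)-F_0(z')|+\E\{\xi_1^2\min(1,\norm{p_0}_\infty|\tau\xi_1|)\}.
\]
The claim now follows from the asymptotic equicontinuity of $\mathbb G_N$.

Summation by parts gives $S_b(0)-S_b(t)=\sum_j(b_{j+1}-b_j)\{W_j(t)-W_j(0)\}$, so
\[
\Bigl|\Delta_b-\frac{\sigma^2}2\int J_0\,db\Bigr|\le(b_N-b_1)\,\Xi_N.
\]
Choose $M_n\to\infty$ so slowly that $M_n\Xi_N\cvp0$. Write $a_n=b_n+b_n'$, where $b_n$ is $a_n$ clipped to $[-M_n,M_n]$. Both parts are increasing, and $\norm{b_n'}\to0$. By~\eqref{eq:parts}, $\int J_0\,db_n'\le\sqrt{i^*}\,\norm{b'_n}\to0$. Hence $\Delta_{b_n}\cvp\sigma^2i^*/2$.

\medskip\noindent\textbf{Step 3: the tails.}
Let $Q(u):=\int_{1/2}^u1/\cM J_0$ and $\varepsilon_i^\dagger:=Q(F_0(\varepsilon_i))$. These variables have the same ranks as the $\varepsilon_i$. Their density is $\cM J_0\circ Q^{-1}$ on the range of $Q$ and zero elsewhere. It is continuous, unimodal and locally Lipschitz on that range, so it is absolutely continuous, with Fisher information $\norm{(\cM J_0)'}^2=i^*$. On $\{0<F_0<1\}$, the map $z\mapsto z-Q(F_0(z))$ has derivative $1-(J_0/\cM J_0)(F_0(z))\ge0$. By the rearrangement inequality, for $b=b_n'$ and every $\pi$,
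\[
\sum_i(b_{\pi(i)}-b_{R_i})(\varepsilon_i-\varepsilon_i^\dagger)\le0.
\]
Using daggers for quantities computed from $\varepsilon^\dagger$, we deduce from~\eqref{eq:Delta} that
\[
0\le\Delta_b\le\Delta_b^\dagger\le S_b^\dagger(0)-S_b^\dagger(1).
\]
The $\xi_i$ are centred and independent of the ranks, so $\E S_b^\dagger(0)^2=\sigma^2\norm{b_n'}^2\to0$. The variable $S_b^\dagger(1)$ is the same statistic computed from the pairs $(\xi_i,\varepsilon_i^\dagger-\xi_i/\sqrt N)$. As $\sigma^2i^*<\infty$, this regression model is differentiable in quadratic mean. The joint law of these pairs is therefore contiguous to that of the pairs $(\xi_i,\varepsilon_i^\dagger)$ \citep[Theorem~7.2 and Example~6.5]{vdv}. So $S_b^\dagger(1)\cvp0$, and $\Delta_{b_n'}\cvp0$.

\medskip\noindent\textbf{Step 4: conclusion.}
Let $V_N:=N^{-1/2}\sum_i(X_i-\E X_1)a_{n,R_i}$. We have shown that for every $s\in\R^d$,
\[
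N\bigl\{D_{a_n}\bigl(e(\theta_0+s/\sqrt N)\bigr)-D_{a_n}(e(\theta_0))\bigr\}=-s^\top V_N+\tfrac12i^*s^\top\Sigma s+o_p(1).
\]
The left-hand side is convex in $s$, and $V_N=O_p(1)$. By the convexity argument of \citet[Basic Corollary]{hp}, every sequence of minimisers satisfies $\sqrt N(\hat\theta-\theta_0)=\Sigma^{-1}V_N/i^*+o_p(1)$.

Finally, let $A_i:=a^*(F_0(\varepsilon_i))=-\psi_0^*(\varepsilon_i)$. These variables have quantile function $a^*$ and a finite second moment, so their empirical quantile function $A^\uparrow$ converges to $a^*$ in $L^2(0,1)$ almost surely. Given the errors, $V_N-N^{-1/2}\sum_i(X_i-\E X_1)A_i$ has mean zero and covariance $\norm{a_n-A^\uparrow}^2\,\Sigma\to0$. Since $N/n\to1$, the theorem follows from the central limit theorem.\qed

\subsubsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:asymp}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
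We may assume that $(1+8\delta)d/n\le1$, since otherwise the bound is infinite. Then $d\le N-2$. Apply Section~\ref{subsec:gauss} to the training fold, with $\kappa=d/N$. We have $d=\Lambda^9\delta^{-13}$, and $K\kappa$ is at least a universal multiple of $\delta d/(kT)$, and hence of $\Lambda^4\delta^{-5}$. So if $\delta$ is below a universal constant, then~\eqref{eq:small} holds and the two coefficients in~\eqref{eq:esterr} satisfy
\begin{equation}\label{eq:tuning}
C\sqrt{\Lambda/k}\le\zeta/6,\qquad C\Lambda K^{-1/2}\le\zeta\sqrt\kappa/6.
\end{equation}
Let $\rho_t:=|\theta^{(t)}-\theta_0|_\Sigma$. The iterate $\theta^{(t)}$ is independent of fold $t$. Given the past, the residuals on that fold are therefore independent with law $P_0*N(0,\rho_t^2)$, up to translation. We work on the event of Proposition~\ref{prop:gordon} and, for each $t$, on an event for fold $t$ of conditional probability at least $1-n^{-3}$. Since $T\le n$, the total failure probability is at most $C/n$. Suppose that the procedure reaches step $t$.

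\medskip\noindent\textbf{Case 1: the training residuals are all equal.}
The procedure stops, and $\varepsilon$ lies in the span of the constant vector and the columns of $G$. As $d\le N-2$, this almost surely forces $\varepsilon$ to be constant, and then $\rho_t=0$.

\medskip
In the other cases the dual vector is a certificate, and Lemma~\ref{lem:calib} applies to $b$.

\medskip\noindent\textbf{Case 2: $\rho_t=0$.}
Let $\alpha$ be the largest mass of an atom of $P_0$. Since $\norm{y_s}_\infty=\sup_z\E\phi((z-\varepsilon_1)/s)$, we have $\limsup_{s\to0}\norm{y_s}_\infty\le\alpha\phi(0)$. Suppose that $\alpha\le4/K$. Then $y_s(u)\le\min\{\omega(\uu),\omega(4/K)\}$ for small $s$. By~\eqref{eq:env} and~\eqref{eq:tuning}, $\Gamma_b(s)\le C\Lambda K^{-1/2}<\sqrt\kappa/2$, which contradicts Lemma~\ref{lem:calib}. So $\alpha>4/K$, and the number of residuals in fold $t$ at this atom is binomial with mean above $8k$. It exceeds $4k$ with probability at least $1-e^{-k}\ge1-n^{-3}$. Then a denominator in~\eqref{eq:Jtilde} vanishes, and the procedure stops with error zero.

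\medskip\noindent\textbf{Case 3: $\rho_t>0$.}
Almost surely no denominator vanishes, and we work on the event of Lemma~\ref{lem:spacings}. Write $\cI_t:=\cI(\rho_t)$. By Lemma~\ref{lem:calib}, $\sqrt\kappa\le2\sqrt{\cI_t}$. So~\eqref{eq:esterr} and~\eqref{eq:tuning} give $|\rho_t\int\tilde J\,da-\Gamma_a(\rho_t)|\le\zeta\sqrt{\cI_t}/2$ whenever $a\in\cA$ and $\norm a=1$. By~\eqref{eq:var} and~\eqref{eq:Imax},
\begin{equation}\label{eq:goodscore}
\bigl|\rho_t\norm{\tilde a}-\sqrt{\cI_t}\bigr|\le\zeta\sqrt{\cI_t}/2,\qquad\Gamma_{\tilde a/\norm{\tilde a}}(\rho_t)\ge(1-\zeta)\sqrt{\cI_t}.
\end{equation}
Applying~\eqref{eq:esterr} to $b$ and using Lemma~\ref{lem:calib} gives $|\rho_t\int\tilde J\,db-\sqrt\kappa|\le\delta\sqrt\kappa/9$. Hence
\[
\Bigl(1-\frac\delta4\Bigr)\sqrt{\frac{\cI_t}\kappa}\le\frac{\norm{\tilde a}}{\int\tilde J\,db}\le\Bigl(1+\frac\delta4\Bigr)\sqrt{\frac{\cI_t}\kappa}.
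\]
If~\eqref{eq:stop} holds, then
\[
\cI_t\le(1+3\delta)^2\kappa\le\frac{(1+3\delta)^2}{1-\delta}\cdot\frac dn<(1+8\delta)\frac dn.
\]
As $\cI$ is increasing, the output then has error $\rho_t\le r_*((1+8\delta)d/n)$. If~\eqref{eq:stop} fails, then $\cI_t\ge(1+\delta)^2\kappa$. By~\eqref{eq:goodscore} and Lemma~\ref{lem:contract}, $\rho_{t+1}\le(1-\gamma)\rho_t$. That lemma holds for all $a$ and $r$ simultaneously, so the dependence of $\tilde a$ and $\rho_t$ on the training fold is harmless.

\medskip
Thus either the procedure stops with error at most $r_*((1+8\delta)d/n)$, or $\rho_T\le e^{-\gamma T}\rho_0\le n^{-1/(200\delta)}\rho_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asymp}]
We first show that $\rho_0=O_p(1)$. Let $a$ be the initial scores, scaled so that $\norm a=1$. Since $D_a(\varepsilon-Gh)\le D_a(\varepsilon)=\ipr a{q(0)}$ at the minimiser, Proposition~\ref{prop:gordon}(a,\,b) gives, for every $s>0$,
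\[
(\rho_0-s)\Gamma_a(s)\le\int_0^{\rho_0}\Gamma_a(t)\,dt\le\bigl(\sqrt{d/N}+2\eta\bigr)\rho_0.
\]
As $n\to\infty$, we have $a\to\Phi^{-1}$ in $L^2(0,1)$, so $\Gamma_a(s)\to\Gamma_{\Phi^{-1}}(s)$ by~\eqref{eq:parts}. By the proof of Proposition~\ref{prop:I}, $\Gamma_{\Phi^{-1}}(s)\to1$ as $s\to\infty$. Fixing $s$ with $\Gamma_{\Phi^{-1}}(s)>\sqrt\kappa$ shows that $\rho_0=O_p(1)$.

Since $\delta\to0$, the second term in Theorem~\ref{thm:main} is $o_p(1/n)$. The estimator $\hat\theta$ belongs to the set $\cE$ of the training fold, so Theorem~\ref{thm:oracle} bounds its error from below, with $N$ in place of $n$. Both claims now follow from Theorems~\ref{thm:oracle} and~\ref{thm:main}, Proposition~\ref{prop:I} and the fact that $N/n\to1$.
\end{proof}

\end{document}
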